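# Rayleigh scattering, radiative transfer and diffusion of long waves in random media of fixed contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation $\partial_t^2u=\nabla\cdot a(x/\varepsilon)\nabla u$ in dimension $d\ge2$, for a fixed random medium that is neither weak, dilute nor smooth. Corrector methods describe its solutions up to times at most $\varepsilon^{-d/2}$. We prove that homogenization holds for $t\ll\varepsilon^{-d}$ and, for non-degenerate media, fails at $t\sim\varepsilon^{-d}$. At that time the mean wave is damped according to Rayleigh's law, and the intensity converges in probability to the solution of a radiative transfer equation. The description remains valid up to time $\varepsilon^{-d-c}$, where transport is diffusive.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d. with values in a standard Borel space. Let $a(x)=a(x,\omega)$ be a measurable real symmetric matrix field such that

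- $\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$;
- $a(x+z,\omega)=a(x,\omega_{z+\cdot})$ for $z\in\mathbb Z^d$;
- $a(x)$ depends only on the $\omega_z$ with $|z-x|<r_0$, for a fixed $r_0\ge\sqrt d$.

This includes random checkerboards and Poisson inclusions of arbitrary contrast. Put
$$L=-\nabla\cdot a(x/\varepsilon)\nabla,\qquad \psi_t=e^{-it\sqrt L}\psi_0 .$$
If $\psi_0=u_0$ is real, then $u_\varepsilon(t)=\operatorname{Re}\psi_t$ solves the wave equation with data $(u_0,0)$. This is the problem studied by Benoit and Gloria [BG].

### 1.2 Previous results

For these media, [BG] approximates $u_\varepsilon$ by a deterministic dispersive wave for $t\ll\varepsilon^{-\lfloor d/2\rfloor}$, up to logarithms. It deduces "asymptotic ballistic transport" of order up to $\lfloor d/2\rfloor-1$ when $d>2$. The refined expansion of Duerinckx, Gloria and Ruf [DGR] is also limited by the existence of correctors, and does not pass $t=\varepsilon^{-d/2}$. Duerinckx and Gloria [DG] showed that an eigenfunction of $-\nabla\cdot a\nabla$ with small eigenvalue $k^2$ has width at least $k^{-\lfloor d/2\rfloor-1+\delta}$.

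Physics predicts a mean free time $\varepsilon^{-d}$ (Rayleigh's law), followed by radiative transfer [RPK] and then diffusion. Rigorous results of this type require weak or dilute disorder. For weak disorder, the kinetic limit is due to Erdős and Yau [EY] for the Schrödinger equation, and to Lukkarinen and Spohn [LS] and Butz [Bu] for classical waves. Diffusion for the weakly random Schrödinger equation is due to Erdős, Salmhofer and Yau [ESY]. Black, Drogin and Hernández [BDH] later gave a much shorter approach.

To my knowledge, no such result was known in a fixed medium of arbitrary contrast. The literature is cited from memory.

### 1.3 Results

Let $\bar a$ be the homogenized matrix and $\nu(\xi)=\sqrt{\xi\cdot\bar a\xi}$. Let $\phi_i$ be the first-order correctors and $\Psi_i=e_i+\nabla\phi_i$. A superscript $z$ means that $\omega_z$ has been replaced by an independent copy $\omega'_z$. Order $\mathbb Z^d$ lexicographically, let $\mathcal F_z=\sigma(\omega_y:y\le z)$, and set
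$$(M_z)_{ij}=\int\Psi_i\cdot(a-a^z)\Psi_j^z,\qquad \mathsf M_z=\mathbb E[M_z|\mathcal F_z],\qquad Q(\xi,\xi')=\mathbb E\,(\xi\cdot\mathsf M_0\xi')^2 .$$
The scattering kernel, total scattering rate and collision operator are
$$\mathsf q(\xi,d\xi')=\frac{\pi Q(\xi,\xi')}{2\nu(\xi)^2}\,\delta\big(\nu(\xi')-\nu(\xi)\big)\frac{d\xi'}{(2\pi)^d},$$
$$\Gamma(\xi)=\int\mathsf q(\xi,d\xi'),\qquad \mathcal Cb(\xi)=\int\big(b(\xi')-b(\xi)\big)\,\mathsf q(\xi,d\xi').$$
The rate $\Gamma$ is homogeneous of degree $d+1$. For $d=3$ this is Rayleigh's fourth-power law.

Call the medium **non-degenerate** if $Q(\xi,\xi)>0$ for all $\xi\ne0$. Section 7.4 verifies this for non-constant scalar checkerboards and Poisson inclusions.

Let $\xi_\tau$ be the jump process with generator $\mathcal C$, and let $X_\tau=\int_0^\tau\nabla\nu(\xi_s)\,ds$. The law of $(X_\tau,\xi_\tau)$ solves the radiative transfer equation
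$$\partial_\tau F+\nabla\nu\cdot\nabla_XF=\mathcal CF .$$
For $P\in\mathbb R^d$, a symbol $b$ and $D=-i\nabla$, put
$$\mathrm{Op}(b)=e^{i\varepsilon^dP\cdot x}\,b(D),\qquad b_\tau(\xi)=\mathbf E\big[e^{iP\cdot X_\tau}b(\xi_\tau)\,\big|\,\xi_0=\xi\big].$$
The quantities $\langle\psi,\mathrm{Op}(b)\psi\rangle$ are the spatial Fourier modes of the phase-space (Wigner) density of $\psi$ at scale $\varepsilon^{-d}$.

Fix a compact interval $I\subset(0,\infty)$. Call $\psi_0$ **admissible** if
$$\|\psi_0\|_2\le1,\qquad \||x|\psi_0\|_2\le\varepsilon^{-2d},\qquad \operatorname{supp}\hat\psi_0\subset\{\nu\in I\}.$$

**Theorem 1.** There is $c=c(d)>0$ with the following property. For each $I$ there are deterministic real symbols $\nu_\varepsilon$, converging to $\nu$ in $C^\infty$ near $\{\nu\in I\}$, such that the estimates below hold for all deterministic admissible $\psi_0$ and all $0\le t\le\varepsilon^{-d-c}$. Here $\tau=\varepsilon^dt$.

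(a) *Rayleigh damping:*
$$\big\|\mathbb E\psi_t-e^{-it\nu_\varepsilon(D)-\tau\Gamma(D)/2}\psi_0\big\|_2\le C\varepsilon^{1/3}.$$

(b) *Radiative transfer:* for smooth $b$ supported in $\{\nu\in I\}$, for $P$ in a bounded set, and for $p<\infty$,
$$\big\|\langle\psi_t,\mathrm{Op}(b)\psi_t\rangle-\langle\psi_0,\mathrm{Op}(b_\tau)\psi_0\rangle\big\|_{L^p(\mathbb P)}\le C_p\,\varepsilon^{1/3}.$$

The constants do not depend on $\varepsilon$, $t$ or $\psi_0$.

**Corollary 2 (the exact lifespan of homogenization).** Let $u_0\neq0$ be real, with $\hat u_0$ smooth and supported in $\{\nu\in I\}$.

(a) For all $t\ge0$,
$$\mathbb E\|u_\varepsilon(t)-\operatorname{Re}e^{-it\nu_\varepsilon(D)}u_0\|_2^2\le C(\varepsilon^{1/3}+\varepsilon^dt).$$

(b) If $t=\tau\varepsilon^{-d}$ with $\tau>0$ fixed, then
$$\mathbb E\|u_\varepsilon(t)-\mathbb Eu_\varepsilon(t)\|_2^2\to\tfrac12\int(1-e^{-\tau\Gamma})|\hat u_0|^2 .$$
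In a non-degenerate medium, therefore, no deterministic function approximates $u_\varepsilon$ at this time.

**Corollary 3 (from ballistic to diffusive transport).** Fix any $\psi_0\in L^2$ of norm one. Give $\xi_0$ the law $|\hat\psi_0|^2d\xi$, and let $F$ be bounded and continuous.

(a) For fixed $\tau$, $\int F(\varepsilon^dx)|\psi_{\tau\varepsilon^{-d}}|^2dx\to\mathbf EF(X_\tau)$ in probability.

(b) If the medium is non-degenerate and $\tau\to\infty$ with $\tau\le\varepsilon^{-c}$, then
$$\int F(\varepsilon^dx/\sqrt\tau)\,|\psi_{\tau\varepsilon^{-d}}|^2dx\to\mathbf EF\big(\nu(\xi_0)^{-(d+1)/2}\mathcal G\big)\quad\text{in probability}.$$
Here $\mathcal G$ is a centered Gaussian vector independent of $\xi_0$. Its covariance is positive definite and depends only on the medium.

(c) Asymptotic ballistic transport in the sense of [BG, Definition 5.1] holds at every order $0\le\gamma\le d-1$. In a non-degenerate medium it fails for $d-1<\gamma<d-1+c$.

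**Theorem 4 (eigenfunctions).** Let $0<\delta<1$. Almost surely there is $k_0>0$ such that every normalized eigenfunction $u$ of $-\nabla\cdot a\nabla$ with eigenvalue $k^2$, $0<k\le k_0$, satisfies
$$\|u\|_{L^2(B(0,k^{-d-1+\delta}))}\le k^{\delta/4}.$$

These results do not determine the spectral type near zero, and I do not claim that $\nu_\varepsilon^2$ is a polynomial.

### 1.4 Method

Sections 3 and 4 show that, on the relevant energies, $\sqrt L$ is almost unitarily equivalent to a *weakly* random operator with coupling $\varepsilon^{d/2}$. We apply a Schrieffer–Wolff normal form, with smooth filters in the style of Hastings, to $(1+L)^{-1}$. Only first-order correctors enter, so the barrier $\varepsilon^{-d/2}$ disappears. The form $Q$ is the covariance familiar from the fluctuation theory of elliptic homogenization [GM, DGO], written with martingales as in [BSW].

Sections 5 and 6 derive the kinetic equation without diagrams. The use of the noncommutative Khintchine and Stein–Tomas inequalities to obtain resolvent concentration is an idea of [BDH]. We combine it with a cavity identity in the time domain, in the spirit of Stein's method for local dependence.

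## 2. Conventions and quoted results

We write $\|\cdot\|$ for the $L^2$ norm and the operator norm. Inner products are linear in the second argument, the Fourier transform is unitary, and symbols are identified with Fourier multipliers. For small $\kappa>0$, set
$$\lambda=\varepsilon^{d/2}\le\varepsilon,\qquad \rho=\varepsilon^{-\kappa},\qquad T=\lambda^{-2}\rho^{1/2},\qquad \eta=1/T,\qquad N=\varepsilon^{-10d}.$$
We always assume that $\varepsilon$ is small.

For deterministic $Y$, write $X\prec Y$ or $X=O_\prec(Y)$ if
$$\|X\|_{L^p(\mathbb P)}\le C_p\,\rho^AY\qquad\text{for all }p<\infty,$$
where **the exponent $A$ depends only on $d$**. Constants may depend on $\kappa$ and the fixed data, and are uniform in indices such as $x,y,z,j,t$. Only finitely many exponents $A$ occur. We take $\kappa$ so small that $\rho^A\le\varepsilon^{-1/6}$ for all of them.

A quantity is *negligible* if it is $\prec\varepsilon^n$ for every $n$. Events of negligible probability can be ignored for quantities that are surely bounded by a power of $1/\varepsilon$.

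If $X_i\prec Y$ uniformly for $i$ in a lattice of mesh at least $\varepsilon$, then for $s>0$ and $y\in\mathbb R^d$,
$$\sup_i\,\langle (i-y)/N\rangle^{-s}|X_i|\prec Y.\tag{2.1}$$
To see this, bound the $p$-th power of the supremum by a sum and take $p$ large.

We quote five results.

**(Q1) Large-scale Lipschitz estimate** ([AS]; [AKM, Ch. 3]). There are random variables $\mathcal X_z\geq 1$, with moments of every order bounded uniformly in $z$, with the following property. If $r\ge r_0$ and $\nabla\cdot a\nabla v=0$ in $B(z,r)$, then
$$\|\nabla v\|_{L^2(B(z,r_0))}\le\mathcal X_z\,r^{-d/2}\|\nabla v\|_{L^2(B(z,r))}.$$

**(Q2) Corrector bounds** ([AKM, Chs. 4 and 6]; [GO]). The fields $\Psi_i$ are $\mathbb Z^d$-stationary with mean $e_i$, and $a\Psi_i-\bar ae_i=\nabla\cdot\sigma_i$ with $\sigma_i$ skew-symmetric. The variables
$$\|\Psi\|_{L^2(B(x,1))}\qquad\text{and}\qquad\|(\phi,\sigma)\|_{L^2(B(x,1))}/\log(2+|x|)$$
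have moments of every order bounded uniformly in $x$.

**(Q3) Efron–Stein inequality** [BBLM]. Let $X$ be a function of countably many independent variables, and let $X^i$ be obtained by resampling the $i$-th one. For $2\le p<\infty$,
$$\|X-\mathbb EX\|_{L^p}\le C_p\Big\|\Big(\sum_i|X-X^i|^2\Big)^{1/2}\Big\|_{L^p}.$$

**(Q4) Noncommutative Khintchine inequality** ([LP], with symmetrization). For finitely many independent, centered, self-adjoint Hilbert–Schmidt operators $X_j$ and even $p$,
$$\mathbb E\Big\|\sum X_j\Big\|^p\le C_p\,\mathbb E\operatorname{tr}\Big(\sum X_j^2\Big)^{p/2}.$$

**(Q5) Stein–Tomas theorem** [St]. Let $\mu$ be a smooth compactly supported density on a hypersurface of non-vanishing Gaussian curvature in $\mathbb R^d$, $d\ge2$. Then the multiplier $\mu(D)$ is bounded from $L^{6/5}$ to $L^6$. The bound is uniform under smooth small perturbations.

We also use three elementary facts.

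*Quasi-locality.* Call an operator $A$ quasi-local if
$$\|1_{B(x,1)}A1_{B(y,1)}\|\le C_n\langle x-y\rangle^{-n}\quad\text{for all }n,$$
with deterministic constants independent of $\varepsilon$. Such operators form an algebra. They are bounded on polynomially weighted $L^2$ spaces and have bounded commutators with $x$. Put
$$R=(1+L)^{-1},\qquad \bar R=(1+\nu(D)^2)^{-1},\qquad V=R-\bar R .$$
The energy estimate with exponential weights shows that $R$ and $\nabla R$ are quasi-local. By the maximum principle, $R$ is a contraction on $L^\infty$. The symbol $e^{it\bar R}-1$ has order $-2$, with seminorms polynomial in $t$. Hence $e^{it\bar R}$ is quasi-local and bounded on $L^\infty$, with constants polynomial in $t$.

*Comparison of evolutions.* Let $H_1,H_2$ be bounded and self-adjoint, with $\|[x,H_1]\|\le C$. Then $\|\langle x\rangle e^{-itH_1}f\|\le C(\|\langle x\rangle f\|+|t|\|f\|)$, and Duhamel's formula gives
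$$\|(e^{-itH_1}-e^{-itH_2})f\|\le C|t|\,\|(H_1-H_2)\langle x\rangle^{-1}\|\,\big(\|\langle x\rangle f\|+|t|\|f\|\big).\tag{2.2}$$
Write $H_1\simeq H_2$ if $\|(H_1-H_2)\langle x\rangle^{-1}\|\prec1/N$. The two evolutions then differ by $O_\prec(\varepsilon^{6d})$, simultaneously for all admissible data and all $|t|\le\varepsilon^{-2d}$.

*Periodic kernels.* Let $A(x,y)$ be a rapidly decaying kernel that is invariant under translations by $\varepsilon\mathbb Z^d$. If $\chi$ is a fixed compactly supported symbol, then $\chi A\chi$ is the Fourier multiplier
$$\chi(\xi)^2\,\varepsilon^{-d}\int_{[0,\varepsilon)^d}\int A(x,y)e^{-i\xi\cdot(x-y)}\,dy\,dx.\tag{2.3}$$
This holds because $A$ only couples frequencies that differ by an element of $(2\pi/\varepsilon)\mathbb Z^d$.

## 3. The elliptic resolvent

A *bump centered at $y$* is a translate $f_0(\cdot-y)$ of a deterministic Schwartz function. The constants below are independent of $y$ and polynomial in finitely many seminorms of $f_0$. Set
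$$U_z=B(\varepsilon z,\varepsilon r_0),\qquad \mathcal T_z=1_{U_z}\nabla R.$$

**Lemma 3.1.**

(a) $\|V\langle x/N\rangle^{-1}\|\prec\varepsilon$.

(b) For a bump $f$ centered at $y$, let $\mathsf e_z(f)=\|\nabla Rf-\Psi_i(\cdot/\varepsilon)\,\partial_i\bar Rf(\varepsilon z)\|_{L^2(U_z)}$. Then $\sum_z\langle\varepsilon z-y\rangle\,\mathsf e_z(f)^2\prec\varepsilon^2$.

(c) $\|\mathcal T_z\|_{L^\infty\to L^2}\prec\lambda$ and $\|\mathcal T_z\|\prec\varepsilon$.

*Proof.* (a) Let $\tilde f(x)$ be the average of $f$ over $B(x,\varepsilon)$, and let $\tilde u=\bar R\tilde f$. Then $\|f-\tilde f\|_{H^{-1}}\le C\varepsilon\|f\|$. With coefficients and correctors evaluated at $x/\varepsilon$, the standard two-scale identity reads
$$(1+L)\big(R\tilde f-\tilde u-\varepsilon\phi_i\partial_i\tilde u\big)=\varepsilon\nabla\cdot\big((a\phi_i-\sigma_i)\nabla\partial_i\tilde u\big)-\varepsilon\phi_i\partial_i\tilde u .$$
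By (Q2) and (2.1),
$$\mathcal Y:=1+\sup_x\langle x/N\rangle^{-1}\|(\phi,\sigma)\|_{L^2(B(x/\varepsilon,1))}\prec1.$$
The derivatives of $\tilde u$ are local averages of those of $\bar Rf$. Jensen's inequality therefore gives $\|(\phi,\sigma)\nabla^k\tilde u\|\le C\mathcal Y\|\langle x/N\rangle f\|$ for $k=1,2$. The energy estimate yields
$$\|Vf\|+\|\nabla Rf-\Psi_i\partial_i\tilde u\|\le C\varepsilon\mathcal Y\|\langle x/N\rangle f\|.\tag{3.1}$$

(b) By stationarity, assume $|y|\le1$. On $U_z$ we have $|\nabla\tilde u-\nabla\bar Rf(\varepsilon z)|\le C_n\varepsilon\langle\varepsilon z\rangle^{-n}$. Also $\|\Psi(\cdot/\varepsilon)\|_{L^2(U_z)}\prec\lambda$. Together with (3.1), this bounds the sum over $|\varepsilon z|\le\rho$. The remaining sum is negligible by quasi-locality.

(c) Let $u=Rf$ and $F=f-u$, so that $Lu=F$. Let $B_k$, $0\le k\le m$, be the balls with center $\varepsilon z$ and radii $s_k=2^k\varepsilon r_0$, where $s_m\in[1,2)$. Let $v_k\in H^1_0(B_k)$ solve $Lv_k=F$. Then $\|\nabla v_k\|\le Cs_k\|F\|_{L^2(B_k)}$.

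The function $v_{k+1}-v_k$ is $L$-harmonic in $B_k$, and $u-v_m$ is $L$-harmonic in $B_m$. By (Q1),
$$\|\mathcal T_zf\|\le C\mathcal X_z\Big(\sum_{k\le m}(\varepsilon/s_k)^{d/2}s_k\|F\|_{L^2(B_k)}+\lambda\|\nabla u\|_{L^2(B_m)}\Big).$$
By the maximum principle and Caccioppoli's inequality, the bracket is at most $C\lambda\|f\|_\infty$. Since $d\ge2$, it is also at most $C\varepsilon|\log\varepsilon|\,\|f\|$. ∎

**Lemma 3.2.** Let $\theta_j$, with $\nabla\theta_j\in L^2$, solve $\nabla\cdot a^z\nabla\theta_j=\nabla\cdot(a-a^z)\Psi_j$. Then $\Psi_j^z=\Psi_j+\nabla\theta_j$, and
$$(M_z)_{ij}=\int\Psi_i\cdot(a-a^z)\Psi_j+\int\nabla\theta_i\cdot a^z\nabla\theta_j.\tag{3.2}$$
In particular, $M_z$ is symmetric and changes sign when $\omega_z$ and $\omega_z'$ are exchanged. The $\mathsf M_z$ are therefore orthogonal martingale differences.

*Proof.* The function $v=\phi_j^z-\phi_j-\theta_j$ is $a^z$-harmonic. By (Q2) and the Caccioppoli and Poincaré inequalities, $r^{-d/2}\|\nabla v\|_{L^2(B(0,r))}\to0$ in probability. Hence $\nabla v=0$ by (Q1). Testing the equation for $\theta_i$ with $\theta_j$ gives (3.2). By the definition of $M_z$, the exchange sends $M_z$ to $-M_z^{\mathsf T}=-M_z$. ∎

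The next lemma shows that products of the operator $V$, although only of size $\varepsilon$, fluctuate at the much smaller scale $\lambda$.

**Lemma 3.3.** Let $f,f'$ be bumps centered at $y,y'$. Let $k\ge1$ and
$$X=\langle f',e^{it_0\bar R}Ve^{it_1\bar R}\cdots Ve^{it_k\bar R}f\rangle .$$
The following hold, with constants polynomial in the $t_i$.

(a) $X\prec\varepsilon$ and $X-\mathbb EX\prec\lambda$. If $k\ge2$, then $X-\mathbb EX\prec\lambda\varepsilon$.

(b) $\sum_{|\varepsilon z-y|\ge\rho/2}|X-X^z|^2$ is negligible.

(c) Define $\langle f',V^\circ f\rangle=-\varepsilon^d\sum_z\overline{\nabla\bar Rf'(\varepsilon z)}\cdot\mathsf M_z\nabla\bar Rf(\varepsilon z)$. Then
$$\|\langle f',(V-\mathbb EV-V^\circ)f\rangle\|_{L^2(\mathbb P)}\prec\lambda\varepsilon .$$

*Proof.* Call any product of factors $V$ and $e^{it_i\bar R}$ a *word*. For every word $A$ we have, surely, $\|Af\|_\infty\le C$ and $\|\langle\cdot-y\rangle^nAf\|\le C_n$. If $A$ contains a factor $V$, then $\|Af\|\prec\varepsilon$ by Lemma 3.1(a) and stationarity. Splitting space at distance $\rho$ from $y$ improves this to
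$$\|\langle\cdot-y\rangle Af\|\prec\varepsilon.\tag{3.3}$$
In particular, $X\prec\varepsilon$.

The field $\alpha_z=(a-a^z)(\cdot/\varepsilon)$ is supported in $U_z$. The resolvent identity gives
$$V^z-V=R\nabla^*\alpha_z\nabla R^z=\mathcal T_z^*\mathsf t_z\mathcal T_z,\qquad \mathsf t_z=\alpha_z+\alpha_z\nabla R^z\nabla^*\alpha_z,\qquad\|\mathsf t_z\|\le C.$$
Thus $X^z-X$ is a sum of $2^k-1$ terms of the form
$$\langle\mathcal T_zA'f',\ \mathsf s_z\mathcal T_zAf\rangle,$$
where $A$ and $A'$ are words independent of $z$, and $\|\mathsf s_z\|\le C$. If a term contains at least two factors $V^z-V$, then $\|\mathsf s_z\|\le C\|\mathcal T_z\|^2\prec\varepsilon^2$. Assertion (b) follows from the decay of $\nabla RAf$.

The balls $U_z$ have bounded overlap. The sum over $z$ of the squared modulus of such a term is therefore at most
$$C\sup_z\frac{\|\mathsf s_z\|^2\|\mathcal T_z\|^2_{L^\infty\to L^2}}{\langle\varepsilon z-y\rangle}\;\|A'f'\|_\infty^2\;\|\langle\cdot-y\rangle Af\|^2 .$$
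The same bound holds with primed and unprimed objects exchanged. By Lemma 3.1(c) and (2.1), it is $\prec\lambda^2$. If $k\ge2$, then either $\|\mathsf s_z\|\prec\varepsilon^2$ or one of $A,A'$ contains a factor $V$. Using (3.3) in the second case, the bound improves to $\lambda^2\varepsilon^2$. Now (Q3) gives (a).

For (c), take $X=\langle f',Vf\rangle$, so that $X-X^z=-\int\overline{\nabla Rf'}\cdot\alpha_z\nabla R^zf$. Put
$$Y_z=-\varepsilon^d\,\overline{\nabla\bar Rf'(\varepsilon z)}\cdot M_z\nabla\bar Rf(\varepsilon z).$$
Then
$$|X-X^z-Y_z|\le C\,\mathsf e_z(f')\,\|\mathcal T_z^zf\|+C\lambda\|\Psi\|_{L^2(B(z,r_0))}\,\mathsf e_z^z(f).$$
In the last term, exchange $\omega_z$ and $\omega_z'$; this preserves its law. Lemma 3.1(b),(c) and (2.1) then give $\sum_z\mathbb E|X-X^z-Y_z|^2\prec\lambda^2\varepsilon^2$.

Finally, we have the orthogonal decomposition $X-\mathbb EX=\sum_z\mathbb E[X-X^z|\mathcal F_z]$. It telescopes for functions of finitely many variables and extends by density. Together with Lemma 3.2, it gives (c). ∎

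## 4. Reduction to weak disorder

Choose compact intervals $I\Subset I_1\Subset I_2\Subset I_3\subset(0,\infty)$. Write $J^*$ for the image of an interval $J$ under $s\mapsto(1+s^2)^{-1}$. Fix a smooth symbol $0\le\chi\le1$ that equals $1$ on $\{\nu\in I_2\}$ and is supported in the interior of $\{\nu\in I_3\}$. Let $\chi_y=\chi(D)\delta_y$, which is a bump centered at $y$.

**Proposition 4.1.** There is an operator
$$H=h(D)+\chi w\chi,$$
with $h$ real and deterministic and $w$ a random Hermitian kernel, that has the following properties.

**(W1)** The symbol $h$ is bounded in every $C^k$, and $\|h-\nu\|_{C^1(\{\nu\in I_3\})}\prec\varepsilon$. Hence $h\to\nu$ in $C^\infty$ on this set.

**(W2)** The kernel $w$ is centered and $\varepsilon\mathbb Z^d$-stationary. It vanishes for $|x-y|>\rho$, and $|w|\le\rho^A\lambda$ surely. The value $w(x,y)$ depends only on the $\omega_z$ with $|\varepsilon z-\frac{x+y}2|\le\rho$.

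**(W3)** There is a smooth function $S(\xi,\xi')\ge0$, independent of $\varepsilon$ and supported in $(\operatorname{supp}\chi)^2$, such that for every bounded symbol $m$,
$$\Big\|\chi\,\mathbb E[w\chi^2m\,w]\,\chi-\lambda^2\int S(D,\xi')m(\xi')\,d\xi'\Big\|\prec\lambda^2\varepsilon\|m\|_\infty .$$
For $\nu(\xi)\in I$ we have $2\pi S(\xi,\xi')\,\delta(\nu(\xi')-\nu(\xi))\,d\xi'=\mathsf q(\xi,d\xi')$.

**(W4)** $\displaystyle\sup_{\psi_0\text{ admissible}}\ \sup_{|t|\le\varepsilon^{-2d}}\|(e^{-it\sqrt L}-e^{-itH})\psi_0\|\prec\varepsilon$.

*Proof.* Put $n=2d$. Fix a real $\Phi\in C_c^\infty(\mathbb R)$ with $\Phi((1+s^2)^{-1})=s$ for $s\in I_3$. Fix $\ell>0$ with $(n+1)\ell<\operatorname{dist}(I_1^*,\mathbb R\setminus I_2^*)$.

**Step 1: normal form.** Let $\mathsf V$ be any self-adjoint operator with $\delta:=\|\mathsf V\|\le1$. A *polynomial in $\mathsf V$* is a finite sum of terms
$$\int e^{it_0\bar R}\,\mathsf Ve^{it_1\bar R}\cdots\mathsf Ve^{it_k\bar R}\,\mu(dt_0\cdots dt_k),\qquad k\ge1.$$
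Here $\mu$ is a complex measure with finite moments of all orders, independent of $\mathsf V$ and $\varepsilon$. A term of degree $k$ has norm $O(\delta^k)$. Polynomials are stable under products, adjoints and multiplication by smooth functions of $\bar R$.

Choose a real even $\vartheta\in C_c^\infty(-\ell,\ell)$ with $\vartheta(0)=1$, and write $\vartheta(s)=\int F(t)e^{its}dt$. With $X(t)=e^{it\bar R}Xe^{-it\bar R}$, define
$$\mathcal DX=\int F(t)X(t)\,dt,\qquad \mathcal IX=-i\int F(t)\int_0^tX(s)\,ds\,dt .$$
Both maps preserve polynomials, and
$$X-\mathcal DX=[\bar R,\mathcal IX].$$
If $X$ is self-adjoint, then $\mathcal DX$ is self-adjoint and $\mathcal IX$ is skew-adjoint. Moreover, $\mathcal DX$ is *banded*: it does not couple spectral subspaces of $\bar R$ at distance $\ge\ell$.

We construct a skew-adjoint $\Xi=\Xi_1+\dots+\Xi_n$, with $\Xi_k$ of degree $k$. The part of degree $k$ of $e^{\Xi}(\bar R+\mathsf V)e^{-\Xi}$ is $X_k-[\bar R,\Xi_k]$. Here $X_1=\mathsf V$, and $X_k$ is a self-adjoint polynomial determined by $\Xi_1,\dots,\Xi_{k-1}$. Taking $\Xi_k=\mathcal IX_k$ gives
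$$e^{\Xi}(\bar R+\mathsf V)e^{-\Xi}=\bar R+Z+O(\delta^{n+1}),\qquad Z=\sum_{k\le n}\mathcal DX_k.\tag{4.1}$$

Now write $\Phi$ as a Fourier integral and expand $e^{it(\bar R+Z)}$ in its Dyson series to order $n$. This gives a self-adjoint polynomial $W=W(\mathsf V)$ with
$$\Phi(\bar R+Z)=\Phi(\bar R)+W+O(\delta^{n+1}).\tag{4.2}$$
The linear part of $W$ multiplies the Fourier kernel of $\mathsf V$ by
$$\mathfrak m(\xi,\xi')=\vartheta\big(\bar R(\xi)-\bar R(\xi')\big)\,\frac{\Phi(\bar R(\xi))-\Phi(\bar R(\xi'))}{\bar R(\xi)-\bar R(\xi')}.$$

**Step 2: frequency cutoff.** Let $\Pi=1_{I_1^*}(\bar R+Z)$. Let $\Pi_k$ be the spectral projection of $\bar R$ onto the points at distance $\ge k\ell$ from $I_1^*=[c_0-l_0,c_0+l_0]$. Since $Z$ is banded, for $k\ge1$ we have
$$(\bar R-c_0)\Pi_k\Pi=\Pi_k\Pi(\bar R+Z-c_0)\Pi-\Pi_kZ\Pi_{k-1}\Pi .$$
Taking norms,
$$(l_0+k\ell)\|\Pi_k\Pi\|\le l_0\|\Pi_k\Pi\|+\|Z\|\,\|\Pi_{k-1}\Pi\|.$$
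This is the Davis–Kahan argument. Iterating it gives $\|\Pi_k\Pi\|\le(\|Z\|/\ell)^k$, and hence
$$(1-\chi^2)\Pi=O(\delta^{n+1}).$$
Since $\Pi$ commutes with $\Phi(\bar R+Z)$ and $\chi$ commutes with $\Phi(\bar R)$, (4.2) also gives $(1-\chi^2)W\Pi=O(\delta^{n+1})$. Therefore
$$\big(\Phi(\bar R+Z)-H'(\mathsf V)\big)\Pi=O(\delta^{n+1}),\qquad H'(\mathsf V):=\Phi(\bar R)+\chi^2W(\mathsf V)\chi^2 .$$

Choose a smooth $\Theta$ supported in $I_1^*$ and equal to $1$ on $I^*$. Functions in $C_c^\infty$ are operator Lipschitz. For admissible $\psi_0$ we thus have $\psi_0=\Theta(\bar R+Z)\psi_0+O(\delta)$, and so $\psi_0=\Pi\psi_0+O(\delta)$. Using (4.1), $e^\Xi=1+O(\delta)$ and Duhamel's formula, we obtain
$$\|(e^{-it\Phi(\bar R+\mathsf V)}-e^{-itH'(\mathsf V)})\psi_0\|\le C(\delta+|t|\delta^{n+1}).\tag{4.3}$$

**Step 3: application to $L$.** Lemma 3.1(a) and Duhamel's formula give, for every $\Theta\in C_c^\infty(\mathbb R)$,
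$$\|(\Theta(R)-\Theta(\bar R))\langle x/N\rangle^{-1}\|\prec\varepsilon.\tag{4.4}$$
Hence an admissible $\psi_0$ lies within $O_\prec(\varepsilon)$ of a spectral subspace on which $\sqrt L=\Phi(R)$.

Let $V_N=1_{B(0,N)}V1_{B(0,N)}$. Then $\|V_N\|\le1$ and $\|V_N\|\prec\varepsilon$. Quasi-locality gives $V\simeq V_N$. It follows that $\Phi(R)\simeq\Phi(\bar R+V_N)$, by (2.2), and that $H'(V)\simeq H'(V_N)$, by telescoping. Applying (4.3) to $V_N$ proves (W4) with $H'(V)$ in place of $H$.

**Step 4: finite range.** Let $K(x,y)=\langle\chi_x,W(V)\chi_y\rangle$, so that $H'(V)=\Phi(\bar R)+\chi K\chi$. Surely $|K(x,y)|\le C_k\langle x-y\rangle^{-k}$ for every $k$. By Lemma 3.3,
$$K(x,y)\prec\varepsilon,\qquad K(x,y)-\mathbb EK(x,y)\prec\lambda .$$
By (2.3), $h=\Phi(\bar R)+\chi(\mathbb EK)\chi$ is a real multiplier satisfying (W1).

For $|x-y|\le\rho$, let $K_1(x,y)$ be the conditional expectation of $(K-\mathbb EK)(x,y)$ given the variables specified in (W2). Lemma 3.3(b) and (Q3), applied conditionally, show that this conditioning causes a negligible error.

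We have $\|K_1\|_{L^p}\le C_p\rho^{A_1}\lambda$ for some $A_1$. Put
$$K_2=K_1\,1_{\{|K_1|\le\rho^{A_1+1}\lambda\}},\qquad w=(K_2-\mathbb EK_2)\,1_{\{|x-y|\le\rho\}}.$$
Then (W2) holds. By Markov's inequality, for all $k$ and $p$,
$$\|(K-\mathbb EK-w)(x,y)\|_{L^p}\le C_{k,p}\,\varepsilon^k\langle x-y\rangle^{-k}.$$
Use the Hilbert–Schmidt norm on $B(0,N)$ and boundedness outside it. This gives $H\simeq H'(V)$ and proves (W4).

**Step 5: covariance.** Let $w^\circ$ be obtained from the linear part of $K$ by replacing $V$ with $V^\circ$. By Lemma 3.3(a),(c),
$$\|(w-w^\circ)(x,y)\|_{L^2(\mathbb P)}\prec\lambda\varepsilon .$$
The Fourier kernel of $w^\circ$ is
$$\frac{\varepsilon^d}{(2\pi)^d}\sum_ze^{-i(\xi-\xi')\cdot\varepsilon z}\,\mathfrak n(\xi,\xi')\;\xi\cdot\mathsf M_z\xi',\qquad \mathfrak n=-\chi(\xi)\chi(\xi')\,\mathfrak m\,\bar R(\xi)\bar R(\xi').$$
Each summand has a Schwartz kernel centered at $(\varepsilon z,\varepsilon z)$, and the $\mathsf M_z$ are orthogonal. Hence
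$$|\mathbb E[w^\circ(x,y)w^\circ(y',x')]|\le C_k\lambda^2\langle\operatorname{diam}\{x,y,y',x'\}\rangle^{-k}.$$
The corresponding covariance of $w$ vanishes when the diameter exceeds $4\rho$. Everywhere, it differs from that of $w^\circ$ by $O_\prec(\lambda^2\varepsilon)$. The kernel of $\chi^2m$ is bounded by $C\|m\|_\infty$. By Schur's test, we may therefore replace $w$ by $w^\circ$ in (W3).

For $w^\circ$, orthogonality and Poisson summation give the formula in (W3) exactly, with
$$S=(2\pi)^{-d}\chi(\xi)^2\chi(\xi')^2\,\mathfrak n^2\,Q.$$
If $\nu(\xi)=\nu(\xi')\in I$, then $\mathfrak n=-\Phi'(\bar R)\bar R^2=1/(2\nu)$. This identifies $\mathsf q$. ∎

## 5. A local law for $H$

By (W2), we have $\|w\|+\|[x,w]\|\le C\rho^A\lambda$ surely. In particular, $\|[x,H]\|\le C$.

For $j\in\mathbb Z^d$, let $\square_j=\rho(j+[0,1)^d)$ and
$$w_j(x,y)=w(x,y)\,1_{\square_j}\big(\tfrac{x+y}2\big).$$
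Let $1_j$ be the indicator of $B(\rho j,\rho^2)$, so that $\sum_j1_j\le C\rho^d$.

Call a family of random operators $(Y_j)$ **local** if, for some constant $C$, each $Y_j$ equals its compression to $B(\rho j,C\rho)$ and depends only on the $\omega_z$ with $\varepsilon z$ in this ball. Then $Y_j=1_jY_j1_j$. The family $(w_j)$ is local.

Put
$$G(\zeta)=(H-\zeta)^{-1},\qquad g=\chi G\chi,\qquad g_0=\chi(h-\zeta)^{-1}\chi.$$
A superscript $N$ means that $w$ is replaced by $\sum_{|\rho j|\le N}w_j$. Note that $H^N\simeq H$.

**Lemma 5.1.** We have $\sup_{E\in\mathbb R}\|g^N(E\pm i\eta)\|_{L^{6/5}\to L^6}\prec1$. Moreover, for $\zeta=E\pm i\eta$, the kernel of $g$ satisfies
$$\|g(\cdot,y)\|_6+\|g(\cdot,y)\|_\infty\prec1,\qquad \|\langle(\cdot-y)/N\rangle\, g(\cdot,y)\|\prec\lambda^{-1}.\tag{5.1}$$

*Proof.* Let $\lambda^2\le\eta_0\le1$, $\zeta_0=E+i\eta_0$ and $\mathsf B=|h-\zeta_0|^{-1/2}$. Integrating over the level sets of $h$, and using (W1) and (Q5), gives
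$$\|\chi\mathsf B\|_{L^2\to L^6}+\|\mathsf B\chi1_j\|_{\rm HS}\prec1.$$
Let $X_j=\mathsf B\chi w_j\chi\mathsf B$ for $|\rho j|\le N$, and let $X=\sum X_j$. Surely,
$$\sum X_j^2\le\max_j\big(\|w_j\|\,\|\mathsf B\chi1_j\|\big)^2\ \mathsf B\chi\Big(\sum1_j\Big)\chi\mathsf B\le C\rho^{A_2}\lambda^2/\eta_0,$$
and $\operatorname{tr}\sum X_j^2\le CN^d$.

Choose $\eta_0=\rho^{A_2+2}\lambda^2$. Within each residue class of $j$ modulo $4$, the $X_j$ are independent. So (Q4) gives $\mathbb E\|X\|^p\le C_pN^d\rho^{2-p}$, and $\mathbb P(\|X\|>1/4)$ is negligible.

The operator $X$ is Lipschitz in $E$ with constant $C\eta_0^{-2}$, and $\|X\|\le\|w\|$ for $|E|\ge\|h\|_\infty+1$. Using a net, we conclude that outside an event of negligible probability, $\|X\|\le1/2$ for all $E$. Since $(h-\zeta_0)/|h-\zeta_0|$ is unitary, we then have
$$G^N(\zeta_0)=\mathsf B\,\mathsf U\,\mathsf B,\qquad \mathsf U=\Big(\frac{h-\zeta_0}{|h-\zeta_0|}+X\Big)^{-1},\qquad\|\mathsf U\|\le2.\tag{5.2}$$
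This bounds $\|g^N(\zeta_0)\|_{6/5\to6}$ by $C\rho^A$.

To pass to $\zeta=E+i\eta$, write $G_*=G^N(\zeta_0)$ and use
$$G^N(\zeta)=G_*+(\zeta-\zeta_0)\,G_*\big(1+(\zeta-\zeta_0)G^N(\zeta)\big)G_*,\qquad G_*^*G_*=G_*G_*^*=\eta_0^{-1}\operatorname{Im}G_* .$$
These identities give
$$\|g^N(\zeta)\|_{6/5\to6}\le(2+\eta_0/\eta)\|g^N(\zeta_0)\|_{6/5\to6}.$$
Since $\eta_0/\eta\prec1$, the first claim follows. The other sign follows by taking adjoints.

For (5.1), assume $|y|\le1$ by stationarity. From $[x,G]=-G[x,H]G$ we get $\|\langle x\rangle G\chi_y\|\le C\eta^{-2}$. Hence $\|(G-G^N)\chi_y\|\prec\eta^{-3}/N\le1$. All frequencies involved are bounded, so the first claim and Bernstein's inequality give the $L^6$ and $L^\infty$ bounds. Finally,
$$\|G\chi_y\|^2=|\operatorname{Im}g(y,y)|/\eta\prec\lambda^{-2},$$
and the weight contributes at most $C\eta^{-2}/N$. ∎

**Lemma 5.2.** For $\zeta=E+i\eta$, we have $g(x,y)-\mathbb Eg(x,y)\prec\lambda^{1/2}$.

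*Proof.* Resample all $\omega_z$ with $\varepsilon z\in\square_j$, and mark the result with a superscript $j$. Then $\delta_j=w^j-w$ satisfies $\delta_j=1_j\delta_j1_j$ and $\|\delta_j\|\prec\lambda$. Also
$$g^j-g=-g(\delta_j-\delta_jg^j\delta_j)g .$$
By (5.1), there are variables $\mathcal Z_j\prec1$ with
$$|g^j(x,y)-g(x,y)|^2\le\lambda^2\mathcal Z_j\big(\|1_jg(x,\cdot)\|^4+\|1_jg(\cdot,y)\|^4\big).$$
Cauchy–Schwarz and (5.1) give
$$\int\langle(\cdot-y)/N\rangle\,|g(\cdot,y)|^4\le\|\langle(\cdot-y)/N\rangle g(\cdot,y)\|\;\|g(\cdot,y)\|_6^3\prec\lambda^{-1}.$$
The same holds for $g(x,\cdot)$. By Hölder's inequality on each ball and (2.1), we get $\sum_j|g^j(x,y)-g(x,y)|^2\prec\lambda$. Apply (Q3). ∎

The next lemma applies in two settings.

- **Static:** $\mathfrak H=L^2(\mathbb R^d)$, $\mathsf g=g(E+i\eta)$, and $\varphi=g(\cdot,y)$ with $|y|\le1$.
- **Dynamic:** $\mathfrak H=L^2([0,t]\times\mathbb R^d)$ with $t\le T$, and $\varphi_s=\chi e^{-isH}\psi_0$ with $\psi_0$ deterministic and admissible. Here
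$$(\mathsf gF)_s=i\int_0^s\chi e^{-irH}\chi\,F_{s-r}\,dr.$$

In both settings, $\|\langle x/N\rangle\varphi\|_{\mathfrak H}\prec\lambda^{-1}$.

**Lemma 5.3 (cavity identity).** Suppose that a deterministic operator $\bar{\mathsf g}$ on $\mathfrak H$ satisfies
$$\|1_j\bar{\mathsf g}1_j\|\prec1,\qquad\|1_j(\mathsf g-\bar{\mathsf g})1_j\|\prec\lambda^{1/2}.$$
Let $Y=\sum Y_j$, where $(Y_j)$ is a local family of centered operators on $\mathfrak H$ with $\|Y_j\|\le\rho^A\lambda$ surely. Then, for deterministic $f\in\mathfrak H$,
$$\mathbb E\big\langle f,\big(Y+\mathbb E[Y\bar{\mathsf g}w]\big)\varphi\big\rangle\prec\lambda^{3/2}\|f\|,\tag{5.3}$$
$$\mathbb E\big\langle\varphi,\big(Y+\mathbb E[Y\bar{\mathsf g}w+w\bar{\mathsf g}^*Y]\big)\varphi\big\rangle\prec\lambda^{1/2}.\tag{5.4}$$

*Proof.* Let $v_j=\sum_{|k-j|\le C}w_k$, with $C$ so large that $w-v_j$ is independent of $Y_j$. Define $\varphi^{(j)}$ and $\mathsf g^{(j)}$ using $w-v_j$ in place of $w$. The resolvent identity, or Duhamel's formula, gives
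$$\varphi^{(j)}=(1+\mathsf g^{(j)}v_j)\varphi,\qquad \mathsf g^{(j)}=\mathsf g+\mathsf g^{(j)}v_j\mathsf g .$$
We have $\|\mathsf g^{(j)}\|\le T$ surely. Outside an event of negligible probability, $\|v_j\|\,\|1_j\mathsf g1_j\|\le1/2$. The second identity therefore gives
$$\|1_j\mathsf g^{(j)}1_j\|\prec1,\qquad\|1_j(\mathsf g^{(j)}-\bar{\mathsf g})1_j\|\prec\lambda^{1/2}.$$

Since $Y_j$ is centered and independent of $\varphi^{(j)}$,
$$\mathbb E\big\langle(1+\mathsf g^{(j)}v_j)\varphi,\ Y_j(1+\mathsf g^{(j)}v_j)\varphi\big\rangle=0.\tag{5.5}$$
Put $Y_j'=Y_j\bar{\mathsf g}v_j+v_j\bar{\mathsf g}^*Y_j$. Expanding (5.5) gives
$$|\mathbb E\langle\varphi,(Y_j+Y_j')\varphi\rangle|\le\lambda^{5/2}\,\mathbb E\big[\mathcal Z_j\|1_j\varphi\|^2\big],\qquad\mathcal Z_j\prec1 .$$

The family $Y_j'-\mathbb EY_j'$ is again local and centered, and its norms are surely at most $C\rho^A\lambda^2$. Applying (5.5) to it, with a larger cavity, gives
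$$|\mathbb E\langle\varphi,(Y_j'-\mathbb EY_j')\varphi\rangle|\le\lambda^3\,\mathbb E\big[\mathcal Z_j'\|1_j\varphi\|^2\big],\qquad\mathcal Z'_j\prec1 .$$
By (2.1), $\sum_j(\mathcal Z_j+\mathcal Z_j')\|1_j\varphi\|^2\prec\lambda^{-2}$. By independence, $\sum_j\mathbb EY_j'=\mathbb E[Y\bar{\mathsf g}w+w\bar{\mathsf g}^*Y]$. Summing over $j$ proves (5.4).

For (5.3), start from $\mathbb E\langle f,Y_j(1+\mathsf g^{(j)}v_j)\varphi\rangle=0$, and repeat both steps with $Y_j'=Y_j\bar{\mathsf g}v_j$. The total error is at most
$$\lambda^{5/2}\,\mathbb E\sum_j\mathcal Z_j\|1_jf\|\,\|1_j\varphi\|\prec\lambda^{3/2}\|f\|.\qquad∎$$

**Lemma 5.4 (local law).** $\displaystyle\sup_{E\in\mathbb R}\|1_j(g-g_0)(E+i\eta)1_j\|\prec\lambda^{1/2}$.

*Proof.* For $|E|\ge\|h\|_\infty+2$, this follows from the resolvent identity. For bounded $E$, a net of polynomial size reduces the claim to a fixed $\zeta=E+i\eta$. By Lemma 5.2 and stationarity, it then suffices to show
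$$\mathbb Eg(x,y)-g_0(x,y)\prec\lambda^{1/2}\qquad\text{for }|y|\le1,\ |x-y|\le2\rho^2.$$

Lemmas 5.1 and 5.2 allow us to apply (5.3) in the static setting, with $\bar{\mathsf g}=\mathbb Eg$ and $Y=w$. Taking the expectation of $(H-\zeta)G\chi_y=\chi_y$ gives
$$(h-\zeta-\Sigma)\,\mathbb EG\chi_y=\chi_y+O_\prec(\lambda^{3/2})\quad\text{in }L^2,\qquad \Sigma=\chi\,\mathbb E[w(\mathbb Eg)w]\,\chi .$$
The kernel of $\mathbb E[w(\mathbb Eg)w]$ is $O_\prec(\lambda^2)$ and has range $C\rho$. By (2.3), $\Sigma$ is a multiplier with $\|\Sigma\|_{C^3}\prec\lambda^2$. Also $\operatorname{Im}\Sigma\ge0$, because $\operatorname{Im}\mathbb Eg\ge0$.

Set $F_s=h-\zeta-s\Sigma$ for $0\le s\le1$. Then $\operatorname{Im}F_s\le-\eta$, and so $|F_0/F_1|\le1+|\Sigma|/\eta\prec1$. Thus $\int\chi^2|F_1|^{-2}\prec\lambda^{-2}$, and
$$\mathbb Eg(x,y)=\langle\chi_x,F_1^{-1}\chi_y\rangle+O_\prec(\lambda^{1/2}).$$

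The difference between the main term and $g_0(x,y)$ is
$$(2\pi)^{-d}\int_0^1\!\!\int\chi^2e^{i\xi\cdot(x-y)}\,\Sigma\,F_s^{-2}\,d\xi\,ds .$$
Let $\partial$ be the derivative along rays with respect to the coordinate $\nu$. Then $\partial F_s=1+o(1)$ on $\operatorname{supp}\chi$, and
$$F_s^{-2}=-\big((\partial F_s)^{-1}\partial\big)^2\log F_s,\qquad|\log F_s|\le C|\log\eta|.$$
Two integrations by parts show that the difference is $O_\prec(\lambda^2)$. ∎

Let $\mathsf g_0$ be the dynamic operator with $h$ in place of $H$. Conjugating by $e^{-\eta s}$ and using Plancherel's theorem in time, we obtain
$$\|1_j(\mathsf g-\mathsf g_0)1_j\|\le e^{\eta T}\sup_E\|1_j(g-g_0)(E+i\eta)1_j\|\prec\lambda^{1/2}.\tag{5.6}$$
In the same way, $\|1_j\mathsf g_01_j\|\prec1$. Hence **Lemma 5.3 applies in the dynamic setting with $\bar{\mathsf g}=\mathsf g_0$.**

## 6. Proof of Theorem 1

By (W4), we may take $\psi_s=e^{-isH}\psi_0$ in this section. We prove both assertions for $t\le T$, with error $O_\prec(\varepsilon^{1/2})$. The theorem then follows with $c=\kappa/2$. Write $\nu=\nu(\xi)$ and $\nu'=\nu(\xi')$.

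Four radial integrations by parts give $\|1_j\chi^2e^{-irh}1_j\|\prec\langle r\rangle^{-4}$. Let $Y$ be an operator on $L^2(\mathbb R^d)$ of the form in Lemma 5.3. By independence, only nearby pairs $Y_j,w_k$ contribute to the following expectations. Hence
$$\|\mathbb E[Y\chi^2e^{-irh}w]\|+\|\mathbb E[w\chi^2e^{irh}Y]\|\prec\lambda^2\langle r\rangle^{-4}.\tag{6.1}$$
Duhamel's formula gives
$$\psi_{s-r}=e^{irh}\psi_s+O_\prec(\lambda r).\tag{6.2}$$
Finally, put $\mathsf d(r)=\min(\varepsilon\langle r\rangle,\langle r\rangle^{-4})$. Then $\int_0^\infty\mathsf d\le C\varepsilon^{1/2}$.

### 6.1 The mean wave

Define
$$k_r(\xi)=\int S(\xi,\xi')e^{-ir(\nu'-\nu)}d\xi',\qquad \Sigma_0=i\int_0^\infty k_r\,dr .$$
The functions $k_r$ decay rapidly in $r$, together with their derivatives. Thus $\Sigma_0$ is smooth, and
$$\operatorname{Im}\Sigma_0=\pi\int S\,\delta(\nu'-\nu)\,d\xi'\ge0.$$
This equals $\Gamma/2$ on $\{\nu\in I\}$. Put $h_*=h-\lambda^2\Sigma_0$ and $\nu_\varepsilon=\operatorname{Re}h_*$.

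For a deterministic unit vector $f$, let $f_s=(e^{-i(t-s)h_*})^*f$. Then $\|f_s\|\le1$, and
$$\langle f,\mathbb E\psi_t-e^{-ith_*}\psi_0\rangle=-i\,\mathbb E\int_0^t\langle f_s,(\chi w\chi+\lambda^2\Sigma_0)\psi_s\rangle\,ds.\tag{6.3}$$
By (5.3),
$$\mathbb E\int_0^t\langle f_s,\chi w\chi\psi_s\rangle\, ds=-i\,\mathbb E\int_0^t\!\!\int_0^s\big\langle f_s,\chi\,\mathbb E[w\chi^2e^{-irh}w]\,\chi\psi_{s-r}\big\rangle\,dr\,ds+O_\prec(\lambda^{1/2}).$$
Moreover,
$$\chi\,\mathbb E[w\chi^2e^{-irh}w]\,\chi\psi_{s-r}=\lambda^2k_r\psi_s+O_\prec(\lambda^2\mathsf d(r)).$$
The bound $\varepsilon\langle r\rangle$ in $\mathsf d$ comes from (W1), (W3) and (6.2). The bound $\langle r\rangle^{-4}$ holds for each term separately, by (6.1).

Integrating this error costs $O_\prec(\lambda^2T\varepsilon^{1/2})=O_\prec(\varepsilon^{1/2})$. Extending the $r$-integral to infinity costs $O_\prec(\lambda^2)$. The two terms in (6.3) therefore cancel up to $O_\prec(\varepsilon^{1/2})$. This proves (a).

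### 6.2 Expected observables

The symbol $b_\tau$ solves
$$\partial_\tau b_\tau=iP\cdot\nabla\nu\,b_\tau+\mathcal Cb_\tau.$$
It remains supported in $\{\nu\in I\}$, and
$$\|b_\tau\|_{C^n}\le C_n\langle\tau\rangle^n.\tag{6.4}$$

To prove (6.4), use polar coordinates $\xi=\nu\theta$ with $\nu(\theta)=1$. The gain term $\int b(\xi')\mathsf q(\xi,d\xi')$ has a smooth kernel in $(\theta,\theta')$. With or without this term, the equation generates contractions on $L^\infty$. A purely radial derivative of $b_\tau$ solves the full equation, with a source involving only lower derivatives. Any other derivative solves the equation without the gain term, with such a source, because angular derivatives of the gain term fall on its kernel. Induction gives (6.4).

Put $\beta_s=b_{\lambda^2(t-s)}$ and $A_s=\mathrm{Op}(\beta_s)$. Let $\tilde A_s$ be obtained by truncating the kernel of $A_s$ to $|x-y|\le\rho$. Since $\lambda^2t\le\rho^{1/2}$, (6.4) shows that $\|A_s-\tilde A_s\|$ is negligible.

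We have $[h,A_s]=\mathrm{Op}\big((h(\cdot+\lambda^2P)-h)\beta_s\big)$. Hence, by (W1),
$$\partial_sA_s+i[h,A_s]=-\lambda^2\mathrm{Op}(\mathcal C\beta_s)+O_\prec(\lambda^2\varepsilon).$$
Also $\|[\chi,A_s]\|\le C\lambda^2$.

Let $Y_j$ act on $\mathfrak H$ by $i[w_j,\tilde A_s]$ at time $s$, and let $Y=\sum Y_j$. This family satisfies the hypotheses of Lemma 5.3. Integrating the derivative of $\langle\psi_s,A_s\psi_s\rangle$ gives
$$\langle\psi_t,A_t\psi_t\rangle-\langle\psi_0,A_0\psi_0\rangle=\langle\varphi,Y\varphi\rangle_{\mathfrak H}-\lambda^2\int_0^t\langle\psi_s,\mathrm{Op}(\mathcal C\beta_s)\psi_s\rangle\, ds+O_\prec(\varepsilon).\tag{6.5}$$

By (5.4),
$$\mathbb E\langle\varphi,Y\varphi\rangle=\mathbb E\int_0^t\!\!\int_0^s(J_++J_-)\,dr\,ds+O_\prec(\lambda^{1/2}),$$
where
$$J_+=\big\langle\psi_s,\chi\,\mathbb E\big[[w,\tilde A_s]\chi^2e^{-irh}w\big]\chi\,\psi_{s-r}\big\rangle,$$
$$J_-=-\big\langle\psi_{s-r},\chi\,\mathbb E\big[w\chi^2e^{irh}[w,\tilde A_s]\big]\chi\,\psi_s\big\rangle .$$
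Define
$$k_{s,r}(\xi)=\int S(\xi,\xi')\big(\beta_s(\xi')-\beta_s(\xi)\big)e^{-ir(\nu'-\nu)}\,d\xi'.$$
We claim that
$$J_\pm=\lambda^2\langle\psi_s,\mathrm{Op}(k_{s,\pm r})\psi_s\rangle+O_\prec(\lambda^2\mathsf d(r)).$$

Both main terms are $O_\prec(\lambda^2\langle r\rangle^{-4})$, by (6.1) and (6.4). For the other bound, replace $\tilde A_s$ by $A_s$ and move $e^{i\lambda^2P\cdot x}$ to the left. Its commutators with $\chi$, $w$ and $e^{\pm irh}$ are respectively $O(\lambda^2)$, $O_\prec(\lambda^3)$ and $O(\lambda^2r)$. Now apply (W3) with $m=\beta_se^{\mp irh}$ and with $m=e^{\mp irh}$, and use (6.2) and (W1). The resulting error is $O_\prec(\lambda^2\varepsilon\langle r\rangle)$, which proves the claim.

Finally,
$$\int_{\mathbb R}k_{s,r}\,dr=2\pi\int S\,\big(\beta_s(\xi')-\beta_s(\xi)\big)\,\delta(\nu'-\nu)\,d\xi'=\mathcal C\beta_s.$$
Integrating as in Section 6.1 shows that the expectation of (6.5) is $O_\prec(\varepsilon^{1/2})$. This is (b) in expectation.

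### 6.3 Concentration

Let $A$ be a deterministic operator with $\|A\|\le1$, and let $F=\langle\psi_t,A\psi_t\rangle$. It remains to show that $F-\mathbb EF\prec\lambda^{1/2}$. By (2.2), we may replace $H$ by $H^N$. Put
$$n_j(f)^2=\int_0^t\|1_j\chi e^{-isH^N}f\|^2ds,\qquad \mathcal N=\sup_{\|f\|\le1}\sum_jn_j(f)^4 .$$

We first show that $\mathcal N\prec\lambda^{-1}$. Let $\|f\|\le1$. Clearly $\sum_jn_j(f)^2\le C\rho^dT$. The time Fourier transform of $e^{-\eta|s|}e^{-isH^N}$ is $2\operatorname{Im}G^N(E+i\eta)$. By Plancherel, Minkowski and Hölder,
$$\Big(\sum_jn_j(f)^6\Big)^{1/3}\le C\rho^A\int\|\chi\operatorname{Im}G^Nf\|_6^2\,dE\le C\rho^A\sup_E\|g^N\|_{6/5\to6}\int\langle f,\operatorname{Im}G^Nf\rangle\,dE .$$
The last integral is at most $\pi$. Lemma 5.1 and Cauchy–Schwarz now give $\mathcal N\prec T^{1/2}\prec\lambda^{-1}$.

Resample the block $\square_j$, as in Lemma 5.2. Only polynomially many blocks affect $H^N$. We have $\varphi^j=\varphi-\mathsf g^j\delta_j\varphi$. By Lemma 5.1 and the argument for (5.6), $\|1_j\mathsf g^j1_j\|\prec1$. Also,
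$$\Delta_j:=\psi_t^j-\psi_t=-i\int_0^te^{-i(t-s)H^N}\chi\,\delta_j\varphi^j_s\,ds .$$
Hence there is $\mathcal Z\prec1$ such that, for all $j$ and $f$,
$$|\langle e^{-itH^N}f,\Delta_j\rangle|\le\lambda\mathcal Z\,n_j(f)\,n_j(\psi_0).$$
In particular, $\|\Delta_j\|\le\lambda\mathcal Z\mathcal N^{1/4}n_j(\psi_0)$. Since
$$F^j-F=\langle A^*\psi_t,\Delta_j\rangle+\langle\Delta_j,A\psi_t\rangle+\langle\Delta_j,A\Delta_j\rangle,$$
we obtain
$$\sum_j|F^j-F|^2\le C(\lambda^2\mathcal Z^2\mathcal N+\lambda^4\mathcal Z^4\mathcal N^2)\prec\lambda.$$
Now (Q3) completes the proof of Theorem 1. ∎

## 7. Consequences

We return to the notation $\psi_t=e^{-it\sqrt L}\psi_0$.

### 7.1 Proof of Corollary 2

By unitarity and Theorem 1(a), for $t\le\varepsilon^{-d-c}$,
$$\mathbb E\|\psi_t-e^{-it\nu_\varepsilon}u_0\|^2=2\int(1-e^{-\tau\Gamma/2})|\hat u_0|^2+O(\varepsilon^{1/3}).$$
Taking real parts gives (a). For later times, (a) is trivial.

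For (b), use the identities
$$\mathbb E\|u_\varepsilon(t)\|^2=\tfrac12\|u_0\|^2+\tfrac12\operatorname{Re}\langle u_0,\mathbb E\psi_{2t}\rangle,$$
$$\|\mathbb Eu_\varepsilon(t)\|^2=\tfrac12\|\mathbb E\psi_t\|^2+\tfrac12\operatorname{Re}\int(\mathbb E\psi_t)^2 .$$
Let $t\to\infty$ with $\tau$ bounded. By Theorem 1(a), the last term in each identity is, up to $o(1)$, an oscillatory integral. The phases are $2t\nu_\varepsilon(\xi)$ and $t(\nu_\varepsilon(\xi)+\nu_\varepsilon(-\xi))$. Both integrals tend to zero by a radial integration by parts. Thus
$$\mathbb E\|u_\varepsilon(t)\|^2=\tfrac12\|u_0\|^2+o(1),\qquad\|\mathbb Eu_\varepsilon(t)\|^2=\tfrac12\int e^{-\tau\Gamma}|\hat u_0|^2+o(1).\tag{7.1}$$
Subtracting proves (b). ∎

### 7.2 Proof of Corollary 3

For (a) and (b), unitarity and density allow us to assume $\hat\psi_0\in C_c^\infty(\mathbb R^d\setminus0)$. Take a smooth cutoff $0\le b\le1$ that depends only on $\nu$ and equals $1$ on $\operatorname{supp}\hat\psi_0$.

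With $P=0$, Theorem 1(b) gives $\|(1-b(D))\psi_t\|\to0$ in probability. Applying it again gives, uniformly for bounded $P$ and $\tau\le\varepsilon^{-c}$,
$$\mathbb E\Big|\int e^{i\varepsilon^dP\cdot x}|\psi_t|^2dx-\mathbf Ee^{iP\cdot X_\tau}\Big|\to0.\tag{7.2}$$
Convergence of characteristic functions proves (a).

For (b), consider the connected ellipsoid $\{\nu=1\}$ with the normalized measure $\delta(\nu-1)d\xi$. The jump density is continuous, symmetric and positive near the diagonal. The process therefore satisfies Doeblin's condition.

Since $\nabla\nu$ is odd, it has mean zero, so $-\mathcal Cv=\nabla\nu$ has a bounded solution $v$. The process $X_\tau+v(\xi_\tau)$ is a martingale with bounded jumps. The martingale central limit theorem gives $X_\tau/\sqrt\tau\Rightarrow\mathcal G$, where
$$\operatorname{Var}(e\cdot\mathcal G)=2\langle e\cdot\nabla\nu,(-\mathcal C)^{-1}e\cdot\nabla\nu\rangle>0\qquad(e\ne0).$$
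On $\{\nu=r\}$, all rates are multiplied by $r^{d+1}$. Using (7.2) with $P/\sqrt\tau$ in place of $P$ proves (b).

For (c), recall the definition in [BG] after the rescaling used in Section 5.2 there. Transport of order $\gamma$ means that, for Gaussian $u_0$ and some $T_0>0$,
$$\int_t^{t+1}\mathbb E\int(1+|x|)^2u_\varepsilon(s,x)^2\,dx\,ds\gtrsim t^2\qquad\text{at }t=T_0\varepsilon^{-1-\gamma}.$$

Suppose $\gamma\le d-1$, so that $\tau$ is bounded. By Jensen's inequality, it suffices to bound $\|1_{\{|x|\ge s/2\}}\mathbb Eu_\varepsilon(s)\|$ from below for $s\in[t,t+1]$.

First take $\hat u_0\in C_c^\infty(\mathbb R^d\setminus0)$. For smooth $\hat f$ supported in $\{\nu\in I\}$,
$$\int e^{iP\cdot x/s}\,|e^{-is\nu_\varepsilon}f|^2dx\to\int e^{iP\cdot\nabla\nu}|\hat f|^2d\xi .$$
Since $|\nabla\nu|\ge1$, Theorem 1(a) shows that the mass of $\mathbb Eu_\varepsilon(s)$ in $\{|x|<s/2\}$ tends to zero. The lower bound then follows from (7.1). It extends to Gaussian data by approximation in $L^2$.

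Now suppose $d-1<\gamma<d-1+c$ and the medium is non-degenerate. By (b), for every $\delta>0$,
$$\mathbb E\|1_{\{|x|>\delta s\}}u_\varepsilon(s)\|^2\to0.$$
Finite propagation speed gives
$$\|1_{\{|x|>\sqrt\Lambda s+r\}}u_\varepsilon(s)\|\le\|1_{\{|x|>r\}}u_0\|.$$
Together these show that the expected second moment is $o(t^2)$. ∎

### 7.3 Proof of Theorem 4

Take $I=[1/2,3]$. Choose a smooth $0\le\Theta\le1$ supported in $I^*$ and equal to $1$ on $[1,2]^*$. Let $\sqrt Lu=Eu$ with $\|u\|=1$ and $E\in[1,2]$. Let $f$ be a unit vector supported in $B(0,r)$, where $r=\varepsilon^{-d+\delta}$. All the following estimates hold simultaneously in $u$, $E$ and $f$.

The function $\psi_0=\Theta(\bar R)f$ is admissible. By (4.4), $\langle u,f\rangle=\langle u,\psi_0\rangle+O_\prec(\varepsilon)$. With $\zeta_0=E+i\eta_0$ as in Lemma 5.1,
$$\langle u,\psi_0\rangle=\eta_0\int_0^\infty e^{it\zeta_0}\langle u,e^{-it\sqrt L}\psi_0\rangle\,dt .$$
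Times $t>\varepsilon^{-2d}$ contribute negligibly. For the other times, replace $\sqrt L$ by $H^N$, using (W4) and (2.2). Then (5.2) gives
$$|\langle u,f\rangle|\le\eta_0\|G^N(\zeta_0)\psi_0\|+O_\prec(\varepsilon)\le2\eta_0^{1/2}\|\mathsf B\chi f\|+O_\prec(\varepsilon).$$

Cover each level set of $h$ in $\operatorname{supp}\chi$ by a bounded number of graphs. Cauchy–Schwarz in the graph direction and Plancherel in the other directions give
$$\int\chi^2|\hat f|^2\,\delta(h-E')\,d\xi\le Cr.$$
Hence $\|\mathsf B\chi f\|^2\prec r$, and
$$\sup_u\|u\|_{L^2(B(0,r))}\prec\varepsilon+\lambda\sqrt r\prec\varepsilon^{\delta/2}.$$

Take $\kappa$ small in terms of $\delta$. The supremum then exceeds $\varepsilon^{\delta/4}$ only with negligible probability. Apply the Borel–Cantelli lemma along $\varepsilon=2^{-n}$, and undo the scaling with $k\in[\varepsilon,2\varepsilon]$. ∎

### 7.4 Non-degeneracy

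Suppose there is a measurable set $J$, with $0<\mathbb P(\omega_0\in J)<1$, such that the event $\mathcal E=\{\omega_0\in J,\ \omega_0'\notin J\}$ has two properties:

- $a\ge a^0$ on $\mathcal E$;
- for almost every $x\in[0,1)^d$, there is positive probability that $\mathcal E$ occurs and $a(x)-a^0(x)$ is positive definite.

For a non-constant scalar checkerboard, take $J=(s,\infty)$ for a suitable $s$. For Poisson inclusions, let $\omega_z$ be the configuration of points in the cell $z+[0,1)^d$. Take $J$ to be the set of non-empty configurations if the inclusions increase $a$, and its complement if they decrease it.

We show that such a medium is non-degenerate. Write $\Psi_\xi=\xi_i\Psi_i$. By the antisymmetry in Lemma 3.2 and by (3.2),
$$\mathbb E[1_J(\omega_0)\,\xi\cdot\mathsf M_0\xi]=\mathbb E[1_{\mathcal E}\,\xi\cdot M_0\xi]\ge\mathbb E\Big[1_{\mathcal E}\int\Psi_\xi\cdot(a-a^0)\Psi_\xi\Big]\ge0 .$$
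If $Q(\xi,\xi)=0$, then $(a-a^0)\Psi_\xi=0$ on $\mathcal E$. Lemma 3.2 then gives $\Psi_\xi^0=\Psi_\xi$ on $\mathcal E$.

By Fubini's theorem, $\Psi_\xi$ does not depend on $\omega_0$. By stationarity it depends on no $\omega_z$, so it is deterministic by (Q3). The second property now forces $\Psi_\xi=0$ on the unit cell. Its mean is $\xi$, so $\xi=0$. ∎
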